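\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\reals}{{\bf R}}
\newcommand{\E}{{\bf E}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\la}{\lessapprox}

\begin{document}
\title[Asymptotic expansions in local Weyl's law]
{Asymptotic expansions in local Weyl's law for almost every metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the leading term of the remainder in local Weyl's law for almost
every metric of class $C^k$, $k>2$, on a closed manifold of dimension
$n>2k+3$. It equals $c_n\tau(x)\lambda^{n-2}$, where $\tau$ is the scalar
curvature, so the lower bound of Jakobson and Polterovich is attained. If
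$n\ge 2k^2-1$, the heat invariants of order less than $k$ give an asymptotic
expansion of the unsmoothed spectral function, with the optimal remainder
exponent $n-k$. Nothing is assumed about the geodesic flow. The proof uses
short time propagation, complex conformal factors and the Efron--Stein
decomposition.
\end{abstract}
\maketitle

\section{Introduction and main results}
\subsection{Spectral function and the Weyl series}
Let $(X,g)$ be a closed connected Riemannian manifold of dimension $n$ and
volume $V$. Denote by $0=\lambda_0<\lambda_1\le\dots$ the eigenvalues of its
Laplacian $\Delta$, and by $\phi_i$ real orthonormal eigenfunctions. Put
$$
N_x(\lambda)=\sum_{\sqrt{\lambda_i}\le\lambda}\phi_i(x)^2
=\frac{\sigma_n}{(2\pi)^n}\lambda^n+R_x(\lambda),
$$
where $\sigma_n$ is the volume of the Euclidean unit ball. For smooth
metrics $R_x(\lambda)=O(\lambda^{n-1})$ (\cite{H}), and the round sphere
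shows that this cannot be improved in general.

Jakobson and Polterovich \cite{JP} studied $R_x$ from below. Write
$f_1=\Omega(f_2)$ if $f_1\ne o(f_2)$. They proved that
\begin{equation}\label{JPbound}
R_x(\lambda)=\Omega(\lambda^{n-2})
\end{equation}
if $n\ge3$ and the scalar curvature $\tau(x)$ is not zero. For $n\ge4$ this
is also their strongest bound on $R_x$ in negative curvature. It comes from
the heat invariants $a_0=1$, $a_1=\tau/6,\dots$, which are defined by
$$
\sum_ie^{-\lambda_it}\phi_i(x)^2\sim(4\pi t)^{-n/2}\sum_ja_j(x)t^j,
\qquad t\to0^+.
$$
Formal inversion of the Laplace transform gives the {\it Weyl series} for
$N_x$, familiar in physics (\cite{Br}, \cite{BH}). The invariant $a_j$
contains $2j$ derivatives of the metric, so for $g\in C^k$ we truncate the
series as follows:
\begin{equation}\label{series}
W_x(\lambda)=\frac1{(4\pi)^{n/2}}\sum_{0\le 2j<k}
\frac{a_j(x)}{\Gamma(\frac n2-j+1)}\,\lambda^{n-2j}.
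\end{equation}
As is pointed out in \cite{JP}, the series cannot be regarded as an
asymptotic expansion, because the available upper bounds for $R_x$ exceed
every one of its correction terms.

Two questions arise. Is \eqref{JPbound} the true order of the remainder for
a typical metric? Does the Weyl series describe the step function $N_x$
itself, without smoothing? We answer both in the affirmative when the
dimension is large compared with $k$.

\subsection{Random metrics}
Fix a real number $k>2$ and an auxiliary smooth metric on $X$ with distance
$d$. For each sufficiently large integer $l$ let $\ell_l=2^{-l}$, choose a
maximal $\ell_l$-separated set $\{y_{l,a}\}_a$, and put
$$
\chi_{l,a}=\chi\Big(\frac{d(\cdot,y_{l,a})}{3\ell_l}\Big),\qquad
\chi(t)=\begin{cases}e^{-1/(1-t^2)},&|t|<1,\\0,&|t|\ge1.\end{cases}
$$
Let $\omega_{l,a}$ be independent random variables with a common density in
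$C_0^\infty(-1,1)$. Given any metric $g_0\in C^k$ and any $c_0>0$, set
\begin{equation}\label{random}
g=e^{2\varphi}g_0,\qquad
\varphi=c_0\sum_l l^{-2}\ell_l^{\,k}\sum_a\omega_{l,a}\chi_{l,a}.
\end{equation}
The law of $\varphi$ has compact support in $C^k(X)$ and does not depend on
$g_0$, and $\|\varphi\|_{C^k}=O(c_0)$. A property that holds almost surely
for every $g_0$ and $c_0$ is therefore dense in each $C^k$ conformal class,
and prevalent there in the sense of \cite{HSY}.

\subsection{Asymptotics for almost every metric}
From now on we assume that
\begin{equation}\label{kappa}
k>2,\quad n>2k+3,\quad\text{and put}\quad
\kappa=\min\Big(k,\ 1+\frac{n-1}{2k+2}\Big).
\end{equation}
Then $\kappa>2$, and $\kappa=k$ exactly when $n\ge2k^2-1$. Admissible values
of $k$ exist in every dimension $n\ge8$.

\begin{theorem}\label{main}
For almost every metric \eqref{random} and every $\epsilon>0$,
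$$
N_x(\lambda)=W_x(\lambda)+O(\lambda^{n-\kappa+\epsilon})
\qquad\text{uniformly in }x\in X.
$$
\end{theorem}

For $n\ge2k^2-1$ every term of \eqref{series} is thus a true term of the
asymptotics. For instance, if $n\ge 8J^2$ and $k$ is slightly larger than
$2J$, then $N_x$ has an expansion containing $a_0,\dots,a_J$. In this range
the exponent of the remainder is exact.

\begin{theorem}\label{optimal}
Let $x\in X$. For almost every metric \eqref{random} and every $\epsilon>0$,
$$
N_x(\lambda)-W_x(\lambda)=\Omega(\lambda^{n-k-\epsilon}).
$$
\end{theorem}

The first correction term gives the following consequences.

\begin{cor}\label{twoterm}
There is $c=c(n,k)>0$ such that almost every metric \eqref{random} satisfies
\begin{equation}\label{second}
R_x(\lambda)=\frac{\tau(x)}{6\,(4\pi)^{n/2}\,\Gamma(n/2)}\,\lambda^{n-2}
+O(\lambda^{n-2-c})
\end{equation}
uniformly in $x$, and
\begin{equation}\label{eigen}
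\lambda_i=4\pi^2\Big(\frac{i}{\sigma_nV}\Big)^{2/n}
-\frac1{6V}\int_X\tau\,dV+O(i^{-c/n}).
\end{equation}
\end{cor}

So \eqref{JPbound} gives the exact order wherever $\tau(x)\ne0$. If $g_0$ is
negatively curved and $c_0$ is small, all the metrics \eqref{random} are
negatively curved. Then $R_x(\lambda)$ is almost surely negative and of
order exactly $\lambda^{n-2}$, for all $x$ and all large $\lambda$. Formula
\eqref{eigen} determines each large eigenvalue up to $o(1)$, as in
Sturm--Liouville theory. In particular, $\lambda_{i+1}-\lambda_i\to0$.

Theorems \ref{main} and \ref{optimal} and the corollary are proved in section
\ref{proofs}.

\subsection{Discussion}
The estimate $R_x=o(\lambda^{n-1})$ holds if the directions of loops at $x$
have measure zero (\cite{Saf}, \cite{SZ}; see \cite{DG} for the integrated
remainder). In nonpositive curvature B\'erard \cite{Be} gained a factor
$\log\lambda$, and Canzani and Galkowski \cite{CG1} obtained this gain under
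weaker dynamical hypotheses. The published result closest to ours is
\cite{CG2}: for a predominant set of metrics of high finite regularity, the
integrated remainder is $O(\lambda^{n-1}(\log\lambda)^{-c})$. Ingremeau and
Vogel \cite{IV} improved sup norm bounds by a power, for random
pseudodifferential perturbations that depend on the frequency. To see the
term \eqref{second} one has to gain more than a whole power of $\lambda$ for
one fixed metric. This means controlling waves for times longer than
$\lambda$, whereas the parametrix used in \cite{Be} and \cite{JP} reaches
times of order $\log\lambda$.

Remainders $o(\lambda^{n-2})$ are known for irrational flat tori of dimension
at least five (\cite{BG}, \cite{Go}), where $a_j=0$ for $j\ge1$. Complete
expansions of the spectral function are known for certain operators on
$\reals^n$ with continuous spectrum (\cite{PS}, \cite{ParS}). We know of no
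earlier theorem that identifies the curvature term for typical metrics on a
closed manifold.

The plan of the proof is as follows. We cut the wave issuing from $x$ into
small cells and write the amplitude of its return to $x$ as a sum over the
cells. Giving one variable $\omega_{l,a}$ a positive imaginary part turns
the corresponding cell into an absorber. It follows that the corresponding
summand has negligible mean in that variable. On the other hand, the whole
amplitude is close to a polynomial in the $\omega_{l,a}$, of degree roughly
the number of cells that a geodesic can visit in the given time. These two
facts force square root cancellation.

Several ingredients are borrowed. Analytic continuation in random coupling
constants goes back to \cite{Ll} and \cite{CFS}. Smoothing the coefficients
at a scale that depends on the frequency is standard, see \cite{BI} and
\cite{Sm}. Closing a resolvent estimate by means of the identity
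\eqref{ward} is the usual practice in random matrix theory (\cite{EY}).

The method has clear limits. It needs $k<(n-3)/2$, so it says nothing about
$C^\infty$ metrics or about dimensions $n\le7$. It also does not decide
whether the bound $\Omega(\lambda^{(n-1)/2})$ of \cite{JP} for the
oscillatory error term is sharp: by Theorem \ref{optimal}, that term is
hidden below the effect of finite regularity.

\section{Resolvent and propagation techniques}\label{determ}
\subsection{The Stieltjes transform}
The metrics \eqref{random} and their inverses are uniformly bounded in $C^k$.
This is the only property used in the present section. All estimates are
uniform in $g$ and $x$.

Let $h>0$ be small, $P=h^2\Delta$ and $G(z)=(P-z)^{-1}$. We write
$\|\cdot\|$ for $L^2$ norms, $H_h^{2,p}$ for the Sobolev space defined by the
derivatives $h\partial$, and $H^2_h=H_h^{2,2}$. For $1<p<\infty$ the operator
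$(1+P)^{-1}:L^p\to H^{2,p}_h$ is bounded uniformly in small $h$
(\cite{Ag}). In particular, for bounded $z$,
\begin{equation}\label{elliptic}
\|G(z)w\|_{H^2_h}\le C(\|G(z)w\|+\|w\|).
\end{equation}
Define $v=h^{n/2}(1+P)^{-n}\delta_x$ by the identity
$\int vw\,dV=h^{n/2}\big((1+P)^{-n}w\big)(x)$.

\begin{lemma}\label{source}
We have $\|v\|\le C$, and $x\mapsto v\in L^2$ has Lipschitz constant
$O(h^{-1})$. Let $g'$ be a real metric, or a complex conformal multiple of
$g$, such that $\rho=\|g-g'\|_{C^0}+h\|g-g'\|_{C^1}$ is small. Then
$\|v-v'\|\le C\rho$, and $v'$ depends holomorphically on the conformal
factor.
\end{lemma}
\begin{proof}
Put $1/p_j=1/2-j/(2n)$. By the Sobolev inequality, $(1+P)^{-1}$ maps
$L^{p_j}$ to $L^{p_{j+1}}$ with norm $O(h^{-1/2})$ for $0\le j<n$. The last
of these maps takes values in $C^1$, since $p_{n-1}=2n$. This gives the
first two claims. The operator $P-P':H_h^{2,p}\to L^p$ has norm $O(\rho)$.
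The other claims follow by expanding each factor $(1+P')^{-1}$ in a Neumann
series.
\end{proof}

Consider the measures on $[0,\infty)$
$$
d\nu(t)=\frac{h^n\,dN_x(\sqrt t/h)}{(1+t)^{2n}},\qquad
d\nu_0(t)=\frac{h^n\,dW_x(\sqrt t/h)}{(1+t)^{2n}},
$$
and their Stieltjes transforms in the upper half-plane,
$$
s(z)=\int\frac{d\nu(t)}{t-z}=\int_X G(z)v\cdot v\,dV,\qquad
s_0(z)=\int\frac{d\nu_0(t)}{t-z}.
$$
Both measures have bounded total variation. The density of $\nu_0$ is
analytic for $t>0$. Hence $s_0$ and each of its derivatives are bounded, up
to the real axis, when $\re z$ lies in a compact subset of $(0,\infty)$. By
the spectral theorem,
\begin{equation}\label{ward}
\|G(z)v\|^2=\frac{\im s(z)}{\im z}.
\end{equation}

Fix a small $\delta>0$. The notation $A\la B$ means $A\le C'h^{-C\delta}B$,
where $C$ depends only on $n$ and $k$. The constant $C'$ may depend on
$\delta$ and on the integers $m,p$ chosen later. Put
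$$
\sigma=h^{1-\delta},\qquad \bar\mu=h^{-1+10\delta}.
$$

\subsection{Smoothing the metric}
For $1\le\mu\le\bar\mu$ let $g^\mu$ be a mollification of $g$ at scale
$1/\mu$, by a kernel with sufficiently many vanishing moments. Then
\begin{equation}\label{moll}
\|g-g^\mu\|_{C^j}\le C\mu^{j-k}\quad(j\le k),\qquad
\|g^\mu\|_{C^j}\le C_j\mu^{(j-k)_+}.
\end{equation}
Objects associated with $g^\mu$ carry the superscript $\mu$, which we replace
by $\sharp$ when $\mu=\bar\mu$. Note that $P-P^\mu:H^2_h\to L^2$ has norm
$O(\mu^{-k})$.

The dilated metrics $\bar\mu^2g^\mu$ have uniformly bounded geometry, and
$P^\mu$ equals $\hbar^2$ times their Laplacian, where
$\hbar=h\bar\mu=h^{10\delta}$. We use two standard consequences of the
semiclassical resolvent parametrix (\cite[Chapter 8]{DS},
\cite[Chapter 14]{Z}).

First, for $\beta\in C_0^\infty(0,\infty)$ the operator $\beta(P^\mu)$ is
pseudodifferential in the dilated coordinates. Modulo $O(h^\infty)$, its
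symbol is supported where $|\xi|^2_{g^\mu}\in\operatorname{supp}\beta$. Fix
a real $\beta$ equal to $1$ on $[\frac14,7]$, and take coordinates centered
at $x$ in which $g(x)$ is the identity. Then
\begin{equation}\label{f}
f:=\beta(P^\sharp)v^\sharp=h^{-n/2}\int e^{iy\cdot\xi/h}b(\xi)\,d\xi
+O_{L^2}(h^\infty),
\end{equation}
with $b$ bounded in $C_0^\infty(\reals^n\setminus0)$. Here and below a fixed
cutoff to the chart is understood.

Second, each step of the parametrix gains a factor $\hbar(\im z)^{-2}$.
Therefore, if $\frac13\le\re z\le6$ and
$\hbar^{2/5}=h^{4\delta}\le\im z\le3$, then for $M$ large
\begin{equation}\label{expansion}
s^\sharp(z)=\sum_{j<M}\frac{h^{2j}a_j^\sharp(x)}{(4\pi)^{n/2}}
\Big\langle\frac{t_+^{n/2-j-1}}{\Gamma(\frac n2-j)},\,
\frac1{(1+t)^{2n}(t-z)}\Big\rangle+O(h^k).
\end{equation}
The distributions in $t$ that occur here are determined by homogeneity in
$h$, and their coefficients by comparison with the heat kernel. The pairings
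in \eqref{expansion} are bounded uniformly in $z$.

\subsection{Short time propagation}
Let $U(t)=e^{-itP^\mu/h}$ and $p(y,\xi)=|\xi|^2_{g^\mu}$. An
{\it $(r,\vartheta)$-cutoff} centered at $(y_0,\xi_0)$ is an operator
$\Op_h\big(c((y-y_0)/r,(\xi-\xi_0)/\vartheta)\big)$ in a chart, with a fixed
profile $c\in C_0^\infty$.

\begin{lemma}\label{propag}
Suppose that $\mu\le\bar\mu$, $0<r\le\vartheta\le1$,
$r\vartheta\ge h^{1-\delta}$ and $\vartheta\ge h^{1-\delta}\mu$. Let
$\gamma(t)$ be a Hamiltonian trajectory of $p$ with bounded momentum. Let
$A$ and $C_t$ be $(r,\vartheta)$-cutoffs centered at $\gamma(0)$ and
$\gamma(t)$, and assume that the profile of $C_t$ equals $1$ near the support
of the profile of $A$. Then
$$
\|(1-C_t)U(t)A\|=O(h^\infty),\qquad |t|\le h^{\delta/2}r/\vartheta.
$$
\end{lemma}
\begin{proof}
We use symbols for which a derivative in $y$ costs $\max(\mu,1/r)$ and a
derivative in $\xi$ costs $1/\vartheta$. Since
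$h\max(\mu,1/r)/\vartheta\le h^\delta$, the usual composition formula and
$L^2$ bounds hold (\cite[Chapter 4]{Z}, after rescaling).

Insert profiles $c_0,\dots,c_M$ between the two given ones, each equal to $1$
near the support of the preceding one. Let $C^j_t$ be the corresponding
cutoffs centered at $\gamma(t)$, with symbols $c^j_t$. Put
$D^j_t=\partial_tC^j_t+\frac ih[P^\mu,C^j_t]$. The Hamiltonian field of $p$
is uniformly Lipschitz for bounded $\xi$, so
$$
\partial_tc^j_t+\{p,c_t^j\}=\big(H_p-H_p(\gamma(t))\big)c^j_t=O(\vartheta/r)
$$
in our symbol class. By \eqref{moll} the remaining terms of the symbol of
$D_t^j$ are $O(h/r^2)$, or $O(h^{q-1}\mu^{q-2}\vartheta^{-q})$ with $q\ge2$,
or smaller. All of these are $O(\vartheta/r)$. Each term contains a
derivative of $c^j_t$, and so vanishes near the support of $c_t^{j-1}$.
Thus
$$
\|D^j_t\|=O(\vartheta/r),\qquad D^j_t=D_t^j(1-C^{j-1}_t)+O(h^\infty).
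$$
Let $e_j$ be the supremum of $\|(1-C_t^j)U(t)A\|$ over the given time
interval. Differentiating $U(-t)(1-C^j_t)U(t)A$ in $t$, we get
$e_j\le Ch^{\delta/2}e_{j-1}+O(h^\infty)$. Hence $e_M=O(h^{M\delta/2})$, and
$M$ is arbitrary.
\end{proof}

By a partition of unity, the lemma says that $U(t)$ moves microlocal
supports along the flow, with errors $O(r)$ in position and $O(\vartheta)$ in
momentum. For
\begin{equation}\label{times}
h^{1-3\delta}\le|t|\le h^{\delta/2}
\end{equation}
we may take $\vartheta=h^\delta$ and $r=h^{\delta/2}|t|$. So at these times a
wave with momentum $\xi$ is displaced by $2tg^{-1}\xi+o(|t|)$. By \eqref{f},
$f$ is negligible outside $|y|\le h^{1-\delta}$ and has momenta bounded away
from zero. Therefore
\begin{equation}\label{noreturn}
\langle U(t)f,f\rangle=O(h^\infty)\quad\text{in the range \eqref{times}.}
\end{equation}

We also need angular pieces of $f$. Rotate the coordinates so that a given
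direction becomes the first axis, and write $\xi=(\xi_1,\xi')$. For
$h^{1/2}\le\theta\le h^\delta$, define $f_\theta$ by inserting the factor
$\zeta(\xi'/\theta){\bf 1}_{\xi_1>0}$ in the integral \eqref{f}. Here
$\zeta\in C_0^\infty$ equals $1$ on the unit ball. By Plancherel's theorem,
$\|f_\theta\|^2=O(\theta^{n-1})$.

\begin{lemma}\label{smoothing}
Let $\mu\le\bar\mu$, $1\le E\le4$ and $G^\mu=G^\mu(E+i\sigma)$. Let $Q$ be a
set of diameter $O(\ell)$, where $h^{1/3}\le\ell\le h^{20\delta}$. Then
$$
\|{\bf 1}_QG^\mu\|\la \ell^{1/2}h^{-1},\qquad
\|G^\mu f_\theta\|_{H^2_h}\la h^{-1/2}\theta^{(n-1)/2}.
$$
\end{lemma}
\begin{proof}
We have
$$
(G^\mu)^*G^\mu=G^\mu(G^\mu)^*=\frac1{2h\sigma}\int_\reals
e^{-\sigma|t|/h}e^{itE/h}U(t)\,dt,
$$
and the times $|t|\ge h^{\delta/2}$ contribute $O(h^\infty)$. By the
displacement property, ${\bf 1}_Q\beta(P^\mu)^2U(t){\bf 1}_Q=O(h^\infty)$ for
$C\ell\le|t|\le h^{\delta/2}$. Hence
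$\|{\bf 1}_Q\beta(P^\mu)G^\mu\|^2=O(\ell/h\sigma)$. Since
$(1-\beta(P^\mu))G^\mu=O(1)$, the first estimate follows.

The function $f_\theta$ is negligible outside the set
$|y_1|\le h^{1-\delta}$, $|y'|\le h^{1-\delta}/\theta$, and its momenta
satisfy $\xi_1\ge c>0$. At the times \eqref{times} it has left the slab
$|y_1|\le h^{1-\delta}$, so
$\langle U(t)f_\theta,f_\theta\rangle=O(h^\infty)$. Thus
$\|G^\mu f_\theta\|^2=O(h^{-3\delta}\sigma^{-1}\theta^{n-1})$, and we
conclude by \eqref{elliptic}.
\end{proof}

\subsection{Asymptotics away from the real axis}
\begin{prop}\label{short}
If $\frac12\le\re z\le5$ and $\sigma/2\le\im z\le2$, then
$$
|s(z)-s_0(z)|\la h^k/\im z .
$$
In particular $s(z)=O(1)$ in this region.
\end{prop}
\begin{proof}
The invariant $a_j$ is a polynomial in $g^{-1}$ and the derivatives of $g$,
in which each monomial contains $2j$ derivatives in total. By \eqref{moll},
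$a_j^\sharp-a_j=O(\bar\mu^{2j-k})$ if $2j<k$, and
$a_j^\sharp=O(\bar\mu^{2j-k})$ if $2j\ge k$. As $h\bar\mu\le1$, formula
\eqref{expansion} gives
\begin{equation}\label{sharp}
s^\sharp(z)-s_0(z)=O(\bar\mu^{-k})
\end{equation}
for $\im z\ge h^{4\delta}$.

To extend this to $\im z\ge\sigma/2$, write
$$
s^\sharp(z)=\langle G^\sharp(z)(1-\beta^2)(P^\sharp)v^\sharp,v^\sharp\rangle
+\frac ih\int_0^\infty e^{itz/h}\langle U(t)f,f\rangle\,dt .
$$
The first term has bounded derivatives. By \eqref{noreturn}, only the times
$t\le h^{1-3\delta}$ matter in the second. Hence
$\partial_z^Ms^\sharp=O(h^{-3\delta(M+1)})$ for $\im z\ge\sigma/2$. For
$\im z<h^{4\delta}$, expand $s^\sharp-s_0$ by Taylor's formula of order $M$
at the point $\re z+2ih^{4\delta}$. The polynomial part is $O(\bar\mu^{-k})$
by Cauchy's inequalities, and the remainder is $O(h^{\delta(M-3)})$. Taking
$M$ large, we obtain \eqref{sharp} in the whole region.

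It remains to compare $s$ with $s^\sharp$. Put $w=G(z)v$ and
$w^\sharp=G^\sharp(z)v^\sharp$. Since $P$ is symmetric,
$$
\int w^\sharp v\,dV=\int wv^\sharp\,dV+\int w\,(P-P^\sharp)w^\sharp\,dV.
$$
Using Lemma \ref{source}, \eqref{elliptic} and \eqref{ward}, we get
$$
|s-s^\sharp|\le C\bar\mu^{-k}(1+\|w\|)(1+\|w^\sharp\|)
\le C\bar\mu^{-k}(\im z)^{-1}(1+|s|^{1/2}).
$$
The factor $\bar\mu^{-k}/\im z$ tends to zero. So $s=O(1)$, and the
proposition follows.
\end{proof}

\subsection{The outgoing wave does not concentrate}
For $1\le E\le4$ and a large integer $m$ put
\begin{equation}\label{u}
K=\big(\sigma G(E+i\sigma)\big)^m,\qquad u=Kv.
\end{equation}
Then
\begin{equation}\label{gamma}
K=i^m\int_0^\infty \frac{h^{-m\delta}t^{m-1}e^{-t/h^\delta}}{(m-1)!}\,
e^{it(E-P)/h}\,dt .
\end{equation}
The weight in \eqref{gamma} is a probability density. Its mass outside
$[h^{2\delta},h^{\delta/2}]$ is $O(h^{m\delta})$.

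\begin{prop}\label{cells}
Let $m\delta\ge n+k+1$, and let $Q$ and $\ell$ be as in Lemma
\ref{smoothing}. Then
$$
\|u\|^2_{L^2(Q)}\la h\ell\,\big(\ell^{n-1}+h^{2k-2}\big).
$$
\end{prop}
\begin{proof}
We pass from $g$ to smoother and smoother metrics. For two metrics, the
resolvent identity gives
\begin{equation}\label{telescope}
K'-K=\sigma^m\sum_{j=1}^m(G')^j(P-P')G^{m+1-j},
\end{equation}
all resolvents being taken at $E+i\sigma$. The operators $\sigma G$ and
$\sigma G'$ are bounded on $L^2$ and on $H^2_h$.

{\it Step 1.} By Proposition \ref{short}, \eqref{ward} and \eqref{elliptic},
$\|Gv\|_{H_h^2}\la h^{-1/2}$. Write
$u-K^\sharp v^\sharp=(K-K^\sharp)v+K^\sharp(v-v^\sharp)$. From
\eqref{telescope} and Lemmas \ref{source} and \ref{smoothing},
$$
\|{\bf 1}_Q(u-K^\sharp v^\sharp)\|\le
C\sigma\|{\bf 1}_QG^\sharp\|\,\bar\mu^{-k}\big(\|Gv\|_{H^2_h}+1\big)
\la(h\ell)^{1/2}h^{k-1}.
$$
Also $K^\sharp v^\sharp=K^\sharp f+O(\sigma^m)$, by the spectral theorem. So
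it suffices to estimate ${\bf 1}_QK^\sharp f$.

{\it Step 2.} Let $\ell/h\le\mu\le\bar\mu$, and put
$\vartheta=h^{1-\delta}\mu$ and $\theta=C_1h^{-2\delta}\vartheta$. We claim
that, for a large constant $C_1$ and a suitable axis,
\begin{equation}\label{sector}
{\bf 1}_QK^{\mu'}f={\bf 1}_QK^{\mu'}f_\theta+O(h^{m\delta}),\qquad
\mu'=\mu,\ \mu/2 .
\end{equation}
By \eqref{gamma} we need only consider $h^{2\delta}\le t\le h^{\delta/2}$.
Apply Lemma \ref{propag} with $r=\vartheta$. The trajectories of $g^{\mu'}$
and of $g$ differ by $O(\mu^{1-k})=O(\vartheta)$, and $\ell\le\vartheta$. So
a momentum $\xi$ of $f$ contributes on $Q$ only if $\exp_x(2t\xi)$ lies
within $O(\vartheta)$ of a fixed point $y_Q\in Q$. The map $\exp_x$ is
uniformly bi-Lipschitz near the origin, because $g\in C^2$. Hence such a
$\xi$ makes an angle $O(\vartheta/t)$ with $\exp_x^{-1}y_Q$. Taking this
direction as the axis proves \eqref{sector}. (If $y_Q$ is far from $x$ or
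equal to $x$, no momentum contributes and any axis will do.)

{\it Step 3.} By \eqref{sector}, \eqref{telescope} and Lemma \ref{smoothing},
\begin{align*}
\|{\bf 1}_Q(K^\mu-K^{\mu/2})f\|
&\la\sigma\cdot\ell^{1/2}h^{-1}\cdot\mu^{-k}\cdot h^{-1/2}\theta^{(n-1)/2}\\
&\la(h\ell)^{1/2}h^{k-1}\vartheta^{(n-1)/2-k}\le(h\ell)^{1/2}h^{k-1},
\end{align*}
since $n-1\ge2k$. Sum this over $\mu=\bar\mu,\bar\mu/2,\dots$ until we reach
the metric $g^{\mu_0}$ with $\ell/h\le\mu_0<2\ell/h$. For $\mu=\mu_0$ we have
$\theta\la\ell$, and \eqref{sector} gives
$$
\|{\bf 1}_QK^{\mu_0}f\|\le C\sigma^2\|{\bf 1}_QG^{\mu_0}\|\,
\|G^{\mu_0}f_\theta\|+O(h^{m\delta})\la(h\ell)^{1/2}\ell^{(n-1)/2}.
$$
Adding these estimates completes the proof.
\end{proof}

\section{Cancellation for random metrics}
\subsection{The return amplitude}
Given $h$, choose $l$ so that $\ell=\ell_l$ and $\alpha=c_0l^{-2}\ell^k$
satisfy
\begin{equation}\label{scale}
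\alpha\ell\asymp h^{1-2\delta}.
\end{equation}
Then $h^{1/(k+1)}\le\ell\la h^{1/(k+1)}$ for small $h$. Freeze the variables
of all other scales, and write $\omega_a$, $\chi_a$, $y_a$ for
$\omega_{l,a}$, $\chi_{l,a}$, $y_{l,a}$. Partition $X$ into $O(\ell^{-n})$
measurable cells $Q_a\subset\{d(\cdot,y_a)\le\ell\}$.

Fix $x$ and $z=E+i\eta$ with $1\le E\le4$ and $h^\kappa\le\eta\le\sigma$.
With $u$ as in \eqref{u}, define
$$
Y=\int_XG(z)u\cdot u\,dV=\sum_aY_a,\qquad
Y_a=\int_{Q_a}G(z)u\cdot u\,dV .
$$
There is no complex conjugation here, so these formulas also make sense for
complex $\omega_a$.

Put $z_1=E+i\sigma$. The remainder of order $2m$ in the Taylor expansion of
$(t-z)^{-1}$ at $z=z_1$ is $(z-z_1)^{2m}(t-z_1)^{-2m}(t-z)^{-1}$. The
remainder for $s$ is therefore $((z-z_1)/\sigma)^{2m}Y$. The remainder for
$s_0$ is $O(\sigma^{2m})$. We estimate the Taylor polynomial of $s-s_0$ by
Proposition \ref{short} and Cauchy's inequalities, and obtain
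\begin{equation}\label{taylor}
|s(z)-s_0(z)|\le|Y|+Ch^{k-C\delta}/\sigma ,
\end{equation}
where the constant in the exponent depends only on $n$ and $k$. In
particular $|s(z)|\le C+|Y|$. Since $\|K\|\le1$, identity \eqref{ward} gives
$\|G(z)u\|^2\le(C+|Y|)/\eta$. By the Cauchy--Schwarz inequality on each cell,
Proposition \ref{cells} and the definition of $\kappa$,
\begin{equation}\label{square}
S^2:=\sum_a|Y_a|^2\la \frac{\ell\,h^{2\kappa-1}}{\eta}\,(1+|Y|).
\end{equation}
We shall show that $|Y|$ is not much larger than $(\alpha/\eta)^{1/2}S$.

\subsection{An orthogonality lemma}
Let $\E_a$ denote expectation in the single variable $\omega_a$, and let
$\|\cdot\|_p$ be the $L^p$ norm in all the variables $\omega_a$.

\begin{lemma}\label{orth}
Let $F=\sum_aF_a$. Suppose that $\sum_a\|\E_aF_a\|_2\le\varepsilon$, and that
$\|F-\Phi\|_2\le\varepsilon$ for some polynomial $\Phi$ in the $\omega_a$ of
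total degree at most $J$. Then
$$
\|F\|_2\le\Big(J\sum_a\|F_a\|_2^2\Big)^{1/2}+3\varepsilon .
$$
\end{lemma}
\begin{proof}
Expand $\Phi$ in products of orthonormal polynomials of the individual
variables; this refines the decomposition of \cite{ES}. Each product that
occurs involves at most $J$ variables, and $1-\E_a$ projects onto the
products involving $\omega_a$. Hence
$\sum_a\|\Phi-\E_a\Phi\|_2^2\le J\|\Phi\|^2_2$. Now
$$
\|\Phi\|_2^2=\sum_a\langle F_a,\Phi-\E_a\Phi\rangle
+\sum_a\langle\E_aF_a,\Phi\rangle+\langle\Phi-F,\Phi\rangle .
$$
The Cauchy--Schwarz inequality gives
$\|\Phi\|_2\le(J\sum_a\|F_a\|^2_2)^{1/2}+2\varepsilon$.
\end{proof}

The next two subsections verify the hypotheses for $F=Y^p$ and
$F_a=Y_aY^{p-1}$.

\subsection{Approximation by polynomials}
\begin{lemma}\label{degree}
There is a polynomial in the $\omega_a$, of total degree
$J\la h/(\ell\eta)$, that differs from $Y$ by $O(h^\infty)$ uniformly for
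$\omega_a\in[-1,1]$.
\end{lemma}
\begin{proof}
Let $\omega$ lie in the complex polydisc $\max_a|\omega_a|\le2$. The supports
of the $\chi_a$ have bounded overlap. Hence $P$ differs from its value at
$\omega=0$ by an operator $H^2_h\to L^2$ of norm $O(\alpha)$. Put
$\eta_1=C_2\alpha$ with $C_2$ large, and note that $\eta_1>\sigma$. By a
Neumann series, $G_1=G(E+i\eta_1)$ is holomorphic on the polydisc and
$\|\eta_1G_1\|\le C$ there. By Lemma \ref{source}, $v$ is also holomorphic
and bounded there.

For real $\omega$, and for $\eta'=\eta$ or $\eta'=\sigma$,
$$
G(E+i\eta')=\sum_{j\ge0}(i\eta'-i\eta_1)^jG_1^{j+1}.
$$
The terms with $j\ge L$ contribute at most $(1-\eta'/\eta_1)^L/\eta'$ in
norm. This is $O(h^\infty)$ if $L=\lceil(\eta_1/\eta)\log^2h\rceil$. Replace
each of the $2m+1$ resolvents in $Y$ by the sum of the first $L$ terms. We
obtain a function $\widetilde Y$ that equals $Y+O(h^\infty)$ for real
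$\omega$. On the polydisc it is holomorphic and bounded by $e^{C_3L}$, where
$C_3$ depends on $m$.

By Cauchy's inequality applied to $t\mapsto\widetilde Y(t\omega)$, the
homogeneous part of degree $j$ of $\widetilde Y$ is at most $2^{-j}e^{C_3L}$
when $\max_a|\omega_a|\le1$. Truncating the Taylor series at degree
$J=\lceil2(C_3+1)L\rceil$ therefore gives an error $O(e^{-L})=O(h^\infty)$.
Finally, $J\la\alpha/\eta\la h/(\ell\eta)$ by \eqref{scale}.
\end{proof}

\subsection{Complex metrics and absorption}
\begin{lemma}\label{absorb}
For every integer $p\ge1$ and every $a$, uniformly in the other variables,
$$
\E_a\big(Y_aY^{p-1}\big)=O(h^{m\delta-p\kappa}).
$$
\end{lemma}
\begin{proof}
Keep the other variables real, and let $|\re\omega_a|\le1$ and
$0\le\im\omega_a\le h^\delta$. The metric becomes $e^{2i\psi}g$. Here $g$ is
a real metric of the family \eqref{random}, and
$\psi=\alpha(\im\omega_a)\chi_a\ge0$. Denote the corresponding operator by
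$P_\psi$. Let $z'$ be $z$ or $z_1$. By the conformal transformation law,
$$
\mathcal L:=e^{2i\psi}(P_\psi-z')
=P-i(n-2)h^2\langle d\psi,d\,\cdot\,\rangle-z'e^{2i\psi}.
$$
Integrating by parts with respect to $g$, we find
$$
-\im\langle\mathcal Lw,w\rangle=
\int\Big(\im(z'e^{2i\psi})+\frac{n-2}2h^2\Delta\psi\Big)|w|^2\,dV.
$$
As $\psi$ is small, $\im(z'e^{2i\psi})\ge\frac32\psi+\frac12\im z'$. The
explicit form of $\chi$ gives $|\Delta\chi_a|\le C_M\ell^{-2}\chi_a^{1-1/M}$
for every $M$. By Young's inequality,
$h^2|\Delta\psi|\le\psi/n+O((h/\ell)^{2M})$. For $M$ large it follows that
\begin{equation}\label{dissip}
-\im\langle\mathcal Lw,w\rangle\ge\int\big(\psi+\tfrac14\im z'\big)|w|^2\,dV.
\end{equation}
The operator $P_\psi-z':H^2_h\to L^2$ is Fredholm of index zero. By
\eqref{dissip} it is invertible, and its inverse has $L^2$ norm at most
$4/\im z'$. Thus $Y$ and $Y_a$ are holomorphic in $\omega_a$ on our
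rectangle, and both are $O(1/\eta)=O(h^{-\kappa})$.

Now let $\im\omega_a=h^\delta$ and $z'=z_1$. On the ball $B_0$ of radius
$2\ell$ about $y_a$ we have $\psi\ge c\alpha h^\delta$. Let
$B\subset B'\subset B_0$ be concentric balls whose radii differ by $\ell/m$.
Choose a cutoff $\zeta$ equal to $1$ on $B$ and supported well inside $B'$.
The interior elliptic estimate gives
$$
\|[\mathcal L,\zeta]w\|\le C\frac h\ell
\big(\|w\|_{L^2(B')}+\|\mathcal Lw\|_{L^2(B')}\big).
$$
Applying \eqref{dissip} to $\zeta w$, we obtain
$$
\|w\|_{L^2(B)}\le\frac C{\alpha h^\delta}
\Big(\|\mathcal Lw\|_{L^2(B')}+\frac h\ell\|w\|_{L^2(B')}\Big).
$$
Take $w=u_j:=(\sigma(P_\psi-z_1)^{-1})^jv$, so that
$|\mathcal Lu_j|=\sigma|u_{j-1}|$. By \eqref{scale},
$$
\|u_j\|_{L^2(B)}\le Ch^\delta
\big(\|u_j\|_{L^2(B')}+\|u_{j-1}\|_{L^2(B')}\big),\qquad 1\le j\le m.
$$
All the $u_j$ are bounded in $L^2(X)$. Iterating $m$ times, starting from
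$u=u_m$ on the ball of radius $\ell$, we get
$\|u\|_{L^2(Q_a)}=O(h^{m\delta})$. Hence
$Y_aY^{p-1}=O(h^{m\delta-p\kappa})$ on the upper side of the rectangle.

Let $\varrho$ be the density of $\omega_a$, and put
$$
\tilde\varrho(t+it')=\sum_{j\le m}\varrho^{(j)}(t)\frac{(it')^j}{j!}.
$$
This function vanishes on the vertical sides of the rectangle, and
$\bar\partial\tilde\varrho=O(h^{m\delta})$ inside it. Green's formula for
$\tilde\varrho\,Y_aY^{p-1}$ now proves the lemma.
\end{proof}

\subsection{Asymptotics near the real axis}
\begin{prop}\label{local}
Fix a small $\delta>0$. Almost surely, for all sufficiently small $h$ of the
form $2^{-j}$,
\begin{equation}\label{locallaw}
|s(z)-s_0(z)|\la h^\kappa/\im z
\end{equation}
for all $x\in X$ and all $z$ with $1\le\re z\le4$ and
$h^\kappa\le\im z\le1$.
\end{prop}
\begin{proof}
For $\im z\ge\sigma$ this is Proposition \ref{short}, since $\kappa\le k$.
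Let $\eta=\im z\le\sigma$. Fix $p$, and then choose $m$ with
$m\delta\ge2p\kappa+n+k+1$. Note that $Y=O(h^{-\kappa})$ and that there are
$O(h^{-n})$ cells. By Lemmas \ref{degree} and \ref{absorb}, we may apply
Lemma \ref{orth} to $F=Y^p$ with degree $pJ$ and
$\varepsilon=O(h^{p\kappa})$. By H\"older's inequality,
$$
\|Y\|_{2p}^p\le(pJ)^{1/2}\|Y\|^{p-1}_{2p}\|S\|_{2p}+O(h^{p\kappa}).
$$
Hence $\|Y\|^2_{2p}\le CJ\|S\|_{2p}^2+Ch^{2\kappa}$. Substituting
\eqref{square} and the bound for $J$, we get
$$
\|Y\|_{2p}^2\la\frac{h^{2\kappa}}{\eta^2}\big(1+\|Y\|_{2p}\big).
$$
Since $\eta\ge h^\kappa$, this implies $\|Y\|_{2p}\la h^\kappa/\eta$. The
bound is uniform in the frozen variables. By \eqref{taylor} and Markov's
inequality, \eqref{locallaw} holds at a given pair $(x,z)$ outside an event
of probability $O(h^{2p\delta})$. The power of $h$ implicit in
\eqref{locallaw} does not depend on $p$.

By Lemma \ref{source}, $s$ is Lipschitz in $(x,z)$ with a constant that is a
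fixed power of $1/h$. The function $s_0$ is uniformly H\"older continuous,
because the $a_j$ with $2j<k$ are. It is therefore enough to verify
\eqref{locallaw} on a net of $O(h^{-C_4})$ points, where $C_4$ depends only
on $n$ and $k$. Choose $p$ with $2p\delta>C_4+1$ and apply the
Borel--Cantelli lemma.
\end{proof}

\section{Proof of the main results}\label{proofs}
\subsection{Proof of Theorem \ref{main}}
Take a metric that satisfies Proposition \ref{local} for a sequence of values
of $\delta$ tending to zero, and fix one of these values. Let
$\eta_0=h^\kappa$ and $1\le E\le4$. Put
$$
I(t)=\frac1\pi\int_1^E\frac{\eta_0\,dE'}{(t-E')^2+\eta_0^2}.
$$
Then
$$
\int I\,d(\nu-\nu_0)=\frac1\pi\im\int_{1+i\eta_0}^{E+i\eta_0}(s-s_0)\,dz .
$$
Replace the segment of integration by the other three sides of the rectangle
with vertices $1+i\eta_0$, $1+i$, $E+i$, $E+i\eta_0$. By \eqref{locallaw},
the absolute value of the integral is $\la h^\kappa$.

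Next we remove the smoothing. We have
$$
|I(t)-{\bf 1}_{(1,E]}(t)|\le C\sum_{e\in\{1,E\}}
\min\Big(1,\frac{\eta_0}{|t-e|}\Big).
$$
For $\eta_0\le\eta\le1$, the positivity of $\nu$ and \eqref{locallaw} give
$$
\nu([e-\eta,e+\eta])\le2\eta\,\im s(e+i\eta)\la\eta .
$$
The same bound holds for $|\nu_0|$, and both measures have bounded total
variation. Summing over dyadic $\eta$, we conclude that
$$
\big|(\nu-\nu_0)\big((1,E]\big)\big|\la h^\kappa,\qquad 1\le E\le4 .
$$
Integrate by parts to remove the weight $(1+t)^{-2n}$. It follows that on
the interval $[h^{-1},2h^{-1}]$ the oscillation of $N_x-W_x$ is
$\la h^{\kappa-n}$, uniformly in $x$. Since $\kappa<n$, summation over
$h=2^{-j}$ gives $N_x(\lambda)-W_x(\lambda)=O(\lambda^{n-\kappa+C\delta})$.
As $\delta$ can be taken arbitrarily small, the theorem is proved. \qed

\subsection{Proof of Corollary \ref{twoterm}}
Formula \eqref{second} follows from Theorem \ref{main} with any
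$c<\min(\kappa-2,2)$, because $a_1=\tau/6$. Let
$\bar\tau=V^{-1}\int_X\tau\,dV$. Integrating over $X$, we get
$$
\#\{i:\lambda_i\le t\}=\frac{\sigma_nV}{(2\pi)^n}
\Big(t+\frac{\bar\tau}6\Big)^{n/2}+O\big(t^{(n-2-c)/2}\big).
$$
Evaluating this at $t=\lambda_i$ and just below $\lambda_i$ gives
\eqref{eigen}. \qed

\subsection{Proof of Theorem \ref{optimal}}
We may assume that $\epsilon<1$. Put $D_h=\nu(\reals)-\nu_0(\reals)$. If
$N_x-W_x=O(\lambda^{n-k-\epsilon})$, then integration by parts gives
$D_h=O(h^{k+\epsilon})$. We show that this almost surely fails, by varying a
single coefficient at the scale of the wavelength.

Let $h=\ell_l$ and $\alpha=c_0l^{-2}h^k$, and let $L$ be a large constant.
Choose $a$ with $|d(x,y_{l,a})-Lh|\le h$. The function $\chi_a=\chi_{l,a}$
vanishes near $x$, so $\nu_0$ does not depend on $\omega=\omega_{l,a}$. Work
in the dilated metric $h^{-2}g$, and let $b_q=(1+\Delta)^{-q}\delta_x$. Then
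$\nu(\reals)=b_{2n}(x)$, and
$$
\partial_\omega\Delta=-\alpha\big(2\chi_a\Delta
+(n-2)\langle d\chi_a,d\,\cdot\,\rangle\big).
$$
Differentiate $(1+\Delta)^{-2n}$, symmetrize, and integrate by parts. This
gives
\begin{equation}\label{variation}
\partial_\omega D_h=\alpha\sum_{q+q'=2n+1}\int\chi_a
\Big(2b_q\Delta b_{q'}+\frac{n-2}2\Delta(b_qb_{q'})\Big)dV,
\end{equation}
where $q,q'\ge1$.

As $h\to0$, the dilated metrics converge in $C^2_{\rm loc}$ to a Euclidean
metric, uniformly in all the random variables. The functions $b_q$ are
positive and have integral $1$. Any weak limit of them is thus the unique
tempered solution of the Euclidean equations $(1+\Delta)b_q=b_{q-1}$,
$b_0=\delta_0$, that is, a Bessel potential. By interior Schauder estimates
the convergence holds in $C^2$ away from the origin.

The Bessel potentials are asymptotic to $C_q|y|^{q-(n+1)/2}e^{-|y|}$ as
$|y|\to\infty$, with $C_q>0$, and these asymptotics can be differentiated.
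So for them the bracket in \eqref{variation} equals
$-(2n-2+o(1))b_qb_{q'}$ at infinity. Fix $L$ large enough. Then
$\partial_\omega D_h\le-c\alpha$ for all small $h$ and all values of the
random variables.

The density of $\omega$ is bounded. Hence the probability that
$|D_h|\le h^{k+\epsilon/2}$ is $O(l^2h^{\epsilon/2})$, which is summable in
$l$. By the Borel--Cantelli lemma, almost surely $|D_h|>h^{k+\epsilon/2}$ for
all large $l$. Letting $\epsilon$ run through a sequence tending to zero
completes the proof. \qed

\begin{thebibliography}{ParS}
\bibitem[Ag]{Ag} S. Agmon, On the eigenfunctions and on the eigenvalues of
general elliptic boundary value problems, Comm. Pure Appl. Math. 15 (1962).
\bibitem[BH]{BH} H. Baltes and E. Hilf, {\it Spectra of finite systems},
Bibliographisches Institut, 1976.
\bibitem[BG]{BG} V. Bentkus and F. G\"otze, Lattice point problems and
distribution of values of quadratic forms, Ann. of Math. 150 (1999).
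\bibitem[Be]{Be} P. B\'erard, On the wave equation on a compact Riemannian
manifold without conjugate points, Math. Z. 155 (1977).
\bibitem[BI]{BI} M. Bronstein and V. Ivrii, Sharp spectral asymptotics for
operators with irregular coefficients I, Comm. PDE 28 (2003).
\bibitem[Br]{Br} F. Brownell, Extended asymptotic eigenvalue distributions
for bounded domains in $n$-space, J. Math. Mech. 6 (1957).
\bibitem[CG1]{CG1} Y. Canzani and J. Galkowski, Weyl remainders: an
application of geodesic beams, Invent. Math. 232 (2023).
\bibitem[CG2]{CG2} Y. Canzani and J. Galkowski, Logarithmic improvements in
the Weyl law and exponential bounds on the number of closed geodesics are
predominant, arXiv:2204.11921.
\bibitem[CFS]{CFS} F. Constantinescu, J. Fr\"ohlich and T. Spencer,
Analyticity of the density of states and replica method for random
Schr\"odinger operators on a lattice, J. Stat. Phys. 34 (1984).
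\bibitem[DS]{DS} M. Dimassi and J. Sj\"ostrand, {\it Spectral asymptotics in
the semi-classical limit}, Cambridge Univ. Press, 1999.
\bibitem[DG]{DG} J. Duistermaat and V. Guillemin, The spectrum of positive
elliptic operators and periodic bicharacteristics, Invent. Math. 29 (1975).
\bibitem[ES]{ES} B. Efron and C. Stein, The jackknife estimate of variance,
Ann. Statist. 9 (1981).
\bibitem[EY]{EY} L. Erd\H os and H.-T. Yau, {\it A dynamical approach to
random matrix theory}, AMS, 2017.
\bibitem[Go]{Go} F. G\"otze, Lattice point problems and values of quadratic
forms, Invent. Math. 157 (2004).
\bibitem[H]{H} L. H\"ormander, The spectral function of an elliptic operator,
Acta Math. 121 (1968).
\bibitem[HSY]{HSY} B. Hunt, T. Sauer and J. Yorke, Prevalence: a
translation-invariant ``almost every'' on infinite-dimensional spaces,
Bull. AMS 27 (1992).
\bibitem[IV]{IV} M. Ingremeau and M. Vogel, Improved $L^\infty$ bounds for
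eigenfunctions under random perturbations in negative curvature,
arXiv:2403.13739.
\bibitem[JP]{JP} D. Jakobson and I. Polterovich, Estimates from below for the
spectral function and for the remainder in local Weyl's law, Geom. Funct.
Anal. 17 (2007).
\bibitem[Ll]{Ll} P. Lloyd, Exactly solvable model of electronic states in a
three-dimensional disordered Hamiltonian, J. Phys. C 2 (1969).
\bibitem[ParS]{ParS} L. Parnovski and R. Shterenberg, Complete asymptotic
expansion of the spectral function of multidimensional almost-periodic
Schr\"odinger operators, Duke Math. J. 165 (2016).
\bibitem[PS]{PS} G. Popov and M. Shubin, Asymptotic expansion of the spectral
function for second-order elliptic operators in $\reals^n$, Funct. Anal.
Appl. 17 (1983).
\bibitem[Saf]{Saf} Yu. Safarov, Asymptotics of the spectral function of a
positive elliptic operator without a nontrapping condition, Funct. Anal.
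Appl. 22 (1988).
\bibitem[Sm]{Sm} H. Smith, Spectral cluster estimates for $C^{1,1}$
coefficients, Amer. J. Math. 128 (2006).
\bibitem[SZ]{SZ} C. Sogge and S. Zelditch, Riemannian manifolds with maximal
eigenfunction growth, Duke Math. J. 114 (2002).
\bibitem[Z]{Z} M. Zworski, {\it Semiclassical analysis}, AMS, 2012.
\end{thebibliography}
\end{document}
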